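\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spec}{Spec}
\newcommand{\cur}[1]{\mathcal{#1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\underline{\delta}}

\title{A Rate of Convergence for Asymptotic Cohomological Functions on Proper Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove an asymptotic formula, with an error term, for every cohomology group of the powers of a line bundle on a proper scheme of dimension $d$ in characteristic $0$. The error lies between $-Cm^{d-1}$ and $Cm^d/\sqrt{\log m}$. The formula is uniform on finitely generated groups of line bundles and allows a twist by a bounded complex. The proof compares two estimates for the torsion in the cohomology of an integral model. For the volume we obtain the optimal error $O(m^{d-1})$ over any field.
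\end{abstract}

\section{Introduction}

Let $X$ be a proper scheme of dimension $d \geq 1$ over a field $k$, and let $\cur{L}$ be a line bundle on $X$. The numbers $h^i(X,\cur{L}^{\otimes m})$ grow at most like $m^d$, and their top order growth is recorded by K\"uronya's asymptotic cohomological functions \cite{Kur},
\[
\widehat{h}^i(X,\cur{L}) = \limsup_{m\to\infty} \frac{h^i(X,\cur{L}^{\otimes m})}{m^d/d!}.
\]
For $i=0$ this is the volume $\vol_X(\cur{L})$. One would like to know how well $\widehat{h}^i(X,\cur{L})\,m^d/d!$ approximates $h^i(X,\cur{L}^{\otimes m})$ for a given $m$.

Earlier work addresses whether the limsup is a limit. For the volume, this was proved by Cutkosky \cite{Cut} when $X$ is generically reduced, and by Li \cite{Li} for every proper $X$. Sharpening an inequality from \cite{BGJKM}, Li also computes the effect of twisting by a bounded complex, and reduces the problem for $i>0$ to reduced schemes. For $i>0$ the limit is known to exist in special cases such as toric varieties \cite{HKP}, and the general case is listed as open in \cite{Kur} and \cite{Li}. (Its existence on projective manifolds is asserted in \cite[Proposition 1.7]{Dem} as a consequence of a Lipschitz estimate, but that estimate alone does not exclude oscillation in $\log m$.)

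In this paper we prove a quantitative statement in characteristic $0$, for all $i$ and without any positivity assumption.

\begin{Theorem}\label{rate}
Let $X$ be a proper scheme of dimension $d\geq 1$ over a field of characteristic $0$, let $\cur{L}$ be a line bundle on $X$, and let $i \geq 0$. Set
\[
\eps_m = \frac{h^i(X,\cur{L}^{\otimes m})}{m^d/d!} - \widehat{h}^i(X,\cur{L}).
\]
There is a constant $C$ such that
\[
-\frac{C}{m} \leq \eps_m \leq \frac{C}{\sqrt{\log m}} \qquad \text{for all } m \geq 2.
\]
Moreover, $\sum_{m\geq 1} \eps_m^2/m < \infty$ and $\eps_m = o(1/\sqrt{\log m})$.
\end{Theorem}

In particular the limsup is a limit. We know of no earlier rate of convergence valid for all $i$. The two inequalities also hold uniformly in the line bundle, and in the presence of a complex. Given line bundles $\cur{L}_1,\dots,\cur{L}_n$ and $a\in\Z^n$, write $\cur{L}^a=\bigotimes_l \cur{L}_l^{\otimes a_l}$ and $|a|=\max_l|a_l|$. For an irreducible component $Y$ of $X$ with generic point $\eta$, write $\rank_Y\cur{F}=\length_{\cO_{X,\eta}}\cur{F}_\eta$.

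\begin{Theorem}\label{uniform}
Let $X$ be as in Theorem \ref{rate}, let $\cur{L}_1,\dots,\cur{L}_n$ be line bundles on $X$, and let $\cur{F}^\bullet$ be a bounded complex of coherent sheaves. Define $E^i(a)$ by
\[
h^i(X,\cur{F}^\bullet\otimes\cur{L}^a)=\frac{1}{d!}\sum_Y\sum_{s+t=i}\rank_Y\cur{H}^t(\cur{F}^\bullet)\cdot\widehat{h}^s(Y,\cur{L}^a|_Y)+E^i(a),
\]
where $Y$ runs over the $d$-dimensional irreducible components of $X$, with their reduced structure. There is a constant $C$ such that, for all $i$ and all $a \in \Z^n$ with $|a|\geq 2$,
\[
-C|a|^{d-1}\leq E^i(a)\leq \frac{C|a|^d}{\sqrt{\log|a|}}.
\]
\end{Theorem}

The bound from above is what allows one to approximate the limit to a prescribed accuracy.

\begin{Corollary}\label{computable}
In characteristic $0$, every $\widehat{h}^i(X,\cur{L})$ is a computable real number.
\end{Corollary}

The lower bound in Theorem \ref{rate} has the best possible order, as $h^d(\mathbf{P}^d,\cO(-m))$ shows. The best possible upper bound would be $\eps_m\leq C/m$. We do not prove this, or any power saving, for general $i$. For the volume it does hold, in every characteristic.

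\begin{Theorem}\label{volume}
Let $X$ be a proper scheme of dimension $d\geq 1$ over any field, and let $\cur{L}$ be a line bundle on $X$. Then
\[
h^0(X,\cur{L}^{\otimes m})=\vol_X(\cur{L})\frac{m^d}{d!}+O(m^{d-1}).
\]
\end{Theorem}

The proof of Theorem \ref{rate} is arithmetic. We spread $X$ out and show that, modulo $p^j$, the normalized lengths of the cohomology of $\cur{L}^{\otimes m}$ and of $\cur{L}^{\otimes pm}$ differ by $O(j/m)$, uniformly in $p$. If $\eps_m$ is much larger than $1/m$, then for large $N$ the bundle $\cur{L}^{\otimes N}$ has excess cohomology modulo $p^j$, with $j$ of order $m\eps_m$, for every prime $p$ with $\lfloor N/p\rfloor=m$. This excess comes from torsion, and these primes contribute a multiple of $N^{d+1}\eps_m^2/m$ to its logarithmic size. Different $m$ use different primes, while the total logarithmic size is $O(N^{d+1})$.

Several of the ideas have earlier sources. Comparing lengths through Frobenius modulo $p$ is Monsky's method in Hilbert--Kunz theory \cite{Mon}; see \cite{Tuc} for uniform estimates of this kind. Lifts of Frobenius whose poles grow linearly with the $p$-adic precision come from Monsky--Washnitzer cohomology \cite{MW,Ked}. Playing divisibility at many primes against the size of a determinant is familiar from Dobrowolski's work on Lehmer's problem \cite{Dob}. Our treatment of nilpotents is that of \cite{Li}.

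The paper is arranged as follows. In Section \ref{section2} we reduce to smooth projective varieties. Section \ref{section3} contains the comparison modulo $p^j$, and Section \ref{section4} the bound on torsion. In Section \ref{section5} we combine them and deduce the results above. The letter $C$ denotes a constant that depends only on the geometric data and may change from line to line.

\section{Perturbation with an Error Term}\label{section2}

We begin with a standard growth estimate, in a form that also applies to families.

\begin{Lemma}\label{growth}
Let $S$ be an integral noetherian affine scheme with infinite function field. Let $\cur{X}$ be projective over $S$, with line bundles $\cur{L}_1,\dots,\cur{L}_n$. Let $\cur{G}$ be a coherent sheaf whose generic fiber has support of dimension at most $e$. There are a dense open $S'\subset S$ and a constant $C$ such that
\[
h^i(\cur{X}_s,\cur{G}_s\otimes\cur{L}^a)\leq C(1+|a|)^e \qquad\text{for all } s\in S',\ a\in\Z^n,\ i\geq 0.
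\]
\end{Lemma}
\begin{proof}
Writing each $\cur{L}_l$ as a difference, we may assume that all $\cur{L}_l$ are very ample over $S$. On the generic fiber, choose a section of $\cur{L}_l$ that vanishes at no associated point of $\cur{G}$. After shrinking $S$, the numbers $h^i(\cur{X}_s,\cur{G}_s)$ are constant and we have exact sequences
\[
0\to\cur{G}\otimes\cur{L}_l^{-1}\to\cur{G}\to\cur{G}_l\to 0
\]
of sheaves flat over $S$. They remain exact on all fibers. If $e=0$ then $\cur{G}_l=0$ and we are done. Otherwise, by induction on $e$, changing one coordinate of $a$ by $1$ changes $h^i$ by at most $C(1+|a|)^{e-1}$ over a dense open set. Now join $0$ to $a$ by at most $n|a|$ such steps.
\end{proof}

For the rest of this section, $X$ is a proper scheme of dimension $d \geq 1$ over an infinite field $k$, with line bundles $\cur{L}_1,\dots,\cur{L}_n$, and $a$ ranges over $\Z^n\setminus\{0\}$.

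\begin{Lemma}\label{generic}
Let $\cur{F}^\bullet$ and $\cur{G}^\bullet$ be bounded complexes of coherent sheaves on $X$. Suppose they become isomorphic in the derived category of an open set $U$ with $\dim(X\setminus U)<d$. Then
\[
h^i(X,\cur{F}^\bullet\otimes\cur{L}^a)=h^i(X,\cur{G}^\bullet\otimes\cur{L}^a)+O(|a|^{d-1}).
\]
\end{Lemma}
\begin{proof}
First we note that the twists by $\cur{L}^a$ of a complex with support of dimension at most $e$ have cohomology of dimension $O(|a|^e)$. By d\'evissage it is enough to consider a sheaf $\cur{E}$ on an integral closed subscheme $Y$ of dimension $e$. Chow's lemma gives a birational $\mu:Y'\to Y$ with $Y'$ projective. The cone of $\cur{E}\to R\mu_*\mu^*\cur{E}$ has smaller support, so the claim follows from Lemma \ref{growth} and induction on $e$.

Let $\cur{I}$ be the ideal of $X\setminus U$. By Deligne's formula \cite[Tag 0G2H]{Stacks}, the given isomorphism is represented by a diagram $\cur{F}^\bullet\leftarrow\cur{I}^N\cur{F}^\bullet\to\cur{G}^\bullet$ in the derived category of $X$. Both cones are supported on $X\setminus U$, and we conclude by the long exact sequences.
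\end{proof}

The next statement is obtained by keeping track of the errors in the argument of \cite[Sections 2 and 3]{Li}.

\begin{Theorem}\label{reduction}
Suppose that $k$ has characteristic $0$. For each $d$-dimensional component $Y$ of $X_{\red}$, let $\widetilde{Y}\to Y$ be a proper birational morphism of varieties. For every bounded complex $\cur{F}^\bullet$ of coherent sheaves,
\[
h^i(X,\cur{F}^\bullet\otimes\cur{L}^a)=\sum_Y\sum_{s+t=i}\rank_Y\cur{H}^t(\cur{F}^\bullet)\cdot h^s(\widetilde{Y},\cur{L}^a)+O(|a|^{d-1}).
\]
\end{Theorem}
\begin{proof}
The derived direct image of $\cO_{\widetilde{Y}}$ is generically $\cO_Y$, so by Lemma \ref{generic} we may take $\widetilde{Y}=Y$. If $X$ is integral, then on a dense open set $\cur{F}^\bullet$ is a direct sum of shifts of $\cO_X$, and Lemma \ref{generic} gives the result.

In general, choose for each $Y$ an affine open neighborhood $U_Y$ of its generic point that meets no other component and has smooth reduction. By smoothness there is a retraction $U_Y\to(U_Y)_{\red}$. Let $X_Y\subset X\times Y$ be the scheme theoretic closure of its graph. Then $(X_Y)_{\red}$ is the diagonal copy of $Y$, and $b_Y:X_Y\to X$ is finite and is an isomorphism over $U_Y$. By Lemma \ref{generic} we may replace $\cur{F}^\bullet$ by $\bigoplus_Y b_{Y*}b_Y^*\cur{F}^\bullet$, the pullbacks being taken termwise. We may therefore assume that $X_{\red}=Y$ and that there is a finite retraction $\pi:X\to Y$.

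Let $\cur{N}$ be the nilradical. Filtering the sheaves $\cur{H}^t(\cur{F}^\bullet)$ by the powers of $\cur{N}$ and using the integral case gives the inequality $\leq$.

For the other inequality, note that $\cur{L}_l\otimes\pi^*(\cur{L}_l|_Y)^{-1}$ is trivial on $Y$. It is therefore given by a cocycle $\exp(\xi_l)$, where $\xi_l$ is a \v{C}ech $1$-cocycle with values in $\cur{N}$. Let $\cur{M}$ be the line bundle on $X\times\A^n$ given by $\exp(\sum_l x_l\xi_l)$, where the $x_l$ are the coordinates on $\A^n$. For fixed $a$, the complex $\cur{F}^\bullet\otimes\cur{M}\otimes\pi^*(\cur{L}^a|_Y)$ has terms flat over $\A^n$, and its fiber at $x=a$ is $\cur{F}^\bullet\otimes\cur{L}^a$. Put $k'=k(x_1,\dots,x_n)$. Semicontinuity and the projection formula give
\[
h^i(X,\cur{F}^\bullet\otimes\cur{L}^a)\geq h^i\bigl(Y_{k'},\pi_*(\cur{F}^\bullet\otimes\cur{M}_{k'})\otimes\cur{L}^a\bigr).
\]
The complex $\pi_*(\cur{F}^\bullet\otimes\cur{M}_{k'})$ does not depend on $a$, and its $t$-th cohomology sheaf has generic rank $\rank_Y\cur{H}^t(\cur{F}^\bullet)$. We finish by applying the integral case to $Y_{k'}$.
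\end{proof}

\section{Frobenius Modulo Prime Powers}\label{section3}

\subsection{An integral model}\label{model}

Let $X$ be an integral smooth projective scheme of dimension $d\geq1$ over a field of characteristic $0$, with finitely many given line bundles. These data descend to a finite extension of a field $K=\Q(t_1,\dots,t_r)$. Regarding the descended scheme as a $K$-scheme multiplies every $h^i$ by the degree of the extension. So we assume that the ground field is $K$.

Choose very ample effective divisors $Z_1,\dots,Z_n$, with sum $Z$, such that:
\begin{enumerate}
\item the given line bundles lie in the group generated by the $\cO(Z_l)$;
\item there are $z_1,\dots,z_d\in H^0(X,\cO(Z))$ defining an \'etale map $X\setminus Z\to\A^d$, and the vector fields $\partial_u=\partial/\partial z_u$ lie in $H^0(X,T_X(Z))$.
\end{enumerate}
To arrange the second condition, take any transcendence basis $z$ of $K(X)$, and add to the list a very ample divisor that contains the non-\'etale locus and dominates the poles of the $z_u$ and the $\partial_u$.

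Let $\Lambda=\Z[t_1,\dots,t_r]$. For a suitable $0\neq\Delta\in\Lambda$, the scheme $X$ extends to a smooth projective scheme $\cur{X}$ over $A=\Lambda[1/\Delta]$, the $Z_l$ extend to very ample relative effective Cartier divisors $\cur{Z}_l$, and the second condition holds over $A$. We write
\[
\cO(a)=\cO\Bigl(\sum_l a_l\cur{Z}_l\Bigr),\qquad h^i(a)=h^i(X,\cO(a)),\qquad \one=(1,\dots,1).
\]

We consider only primes $p\geq p_0$, where $p_0$ depends on these data and is large enough that $p\nmid\Delta$. Then $A$ is contained in the discrete valuation ring $\Lambda_{(p)}$. Let $W$ be the ring of Witt vectors of the perfect closure of $\mathbf{F}_p(t_1,\dots,t_r)$, and let $\sigma$ be its Frobenius automorphism. Teichm\"uller representatives define a flat local map $\Lambda_{(p)}\to W$, and $p$ is a uniformizer of both rings. Set $X_{p,j}=\cur{X}\otimes_A W/p^j$ and
\[
\ell^i_{p,j}(a)=\length_W H^i(X_{p,j},\cO(a)),\qquad
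\tau_p(a)=\sum_i\length_{\Lambda_{(p)}}H^i(\cur{X}_{\Lambda_{(p)}},\cO(a))_{\mathrm{tors}}.
\]
The long exact sequence for multiplication by $p^j$ gives
\begin{equation}\label{coefficients}
j\,h^i(a)\leq \ell^i_{p,j}(a)\leq j\,h^i(a)+\tau_p(a).
\end{equation}
From now on, constants are independent of $p$, $j$, $m$ and $a$.

\begin{Lemma}\label{lipschitz}
Let $m\geq1$ and $|a|,|b|\leq m$. Then $\ell^i_{p,j}(a)\leq Cjm^d$ and
\[
|\ell^i_{p,j}(a)-\ell^i_{p,j}(b)|\leq Cj|a-b|m^{d-1}.
\]
The same estimates hold for $h^i$, without the factor $j$. If $a\leq b$ coordinatewise, the kernel of $H^i(X_{p,j},\cO(a))\to H^i(X_{p,j},\cO(b))$ has length at most $Cj|a-b|m^{d-1}$.
\end{Lemma}
\begin{proof}
Apply Lemma \ref{growth} to $\cO_{\cur{X}}$ and to the $\cO_{\cur{Z}_l}$. After increasing $p_0$, the resulting open subset of $\spec A$ contains every point $(p)$ with $p\geq p_0$. Filtering by powers of $p$ gives the first bound. If $a\leq b$, the sheaf $\cO(b)/\cO(a)$ on $X_{p,j}$ has a filtration with at most $nj|a-b|$ graded pieces, each of which is the restriction of some $\cO(b')$, with $|b'|\leq m$, to some $\cur{Z}_l\otimes W/p$. This bounds both the kernel and the cokernel on cohomology. For arbitrary $a$ and $b$, compare both with their coordinatewise maximum. The proof on the generic fiber is the same.
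\end{proof}

\subsection{Poles of a lift of Frobenius}

Fix $p\geq p_0$ and $1\leq j\leq p$. Let $\iota:U\to X_{p,j}$ be the inclusion of the complement of the $\cur{Z}_l$. Since $z$ is \'etale on $U$, there is a unique $\sigma$-linear ring endomorphism $\Phi$ of $\cO_U$ that lifts the absolute Frobenius and satisfies $\Phi(z_u)=z_u^p$. Let $I=\{0,\dots,p-1\}^d$ and define
\[
\Theta:(\iota_*\cO_U)^I\to\iota_*\cO_U,\qquad (f_\alpha)\mapsto\sum_{\alpha\in I}z^\alpha\Phi(f_\alpha).
\]
This is a $\sigma$-linear isomorphism of sheaves of $W$-modules. Indeed, both sides are flat over $\Z/p^j$, and $\Theta$ is bijective modulo $p$ because $z$ is a $p$-basis. We regard each $\cO(a)$ as a subsheaf of $\iota_*\cO_U$. It is essential that the shift in the next lemma be linear in $j$ and independent of $p$ and $a$.

\begin{Lemma}\label{poles}
Let $c=4d+5$. For every $a\in\Z^n$,
\[
\Theta\bigl(\cO(a)^I\bigr)\subset\cO\bigl(p(a+cj\one)\bigr)
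\qquad\text{and}\qquad
\cO(pa)\subset\Theta\bigl(\cO(a+cj\one)^I\bigr).
\]
\end{Lemma}
\begin{proof}
We work on an affine open $\spec R\subset X_{p,j}$ on which each $\cur{Z}_l$ has an equation $\delta_l$. Put $\delta=\prod_l\delta_l$ and $\ud^a=\prod_l\delta_l^{a_l}$, so that $\cO(a)$ corresponds to $\ud^{-a}R\subset R[1/\delta]$. The element $\delta$ is a non-zero-divisor on $R/p$, hence $R\cap pR[1/\delta]=pR$. By the choice of $Z$ we have $\delta z_u\in R$ and $\delta\partial_u(R)\subset R$. Therefore
\begin{equation}\label{derivative}
\partial_u(\delta^{-e}R)\subset\delta^{-e-2}R\qquad\text{for all } e\in\Z.
\end{equation}

\emph{The first inclusion.} Let $\varpi=p\delta^{-5p}$ and $R'=R[\varpi]\subset R[1/\delta]$. Since $\varpi$ is nilpotent, $1+\varpi R'$ consists of units of $R'$. By smoothness, $R$ has a $\sigma$-linear ring endomorphism $\varphi$ lifting Frobenius. We have $\varphi(\delta)\in\delta^p+pR$, so $\varphi$ extends to $R[1/\delta]$, and
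\[
\varphi(\delta)^{-1}\in\delta^{-p}(1+p\delta^{-p}R').
\]
It follows that $\varphi(\delta^{-e}R)\subset\delta^{-pe}R'$ for $e\geq0$, and that
\[
\eta_u:=z_u^p-\varphi(z_u)\in p\delta^{-2p}R'.
\]
On $R[1/\delta]$ we have Taylor's formula
\[
\Phi(f)=\sum_{\beta_1+\dots+\beta_d<j}\varphi(\partial^\beta f)\,\frac{\eta^\beta}{\beta!}.
\]
Here the factorials are invertible because $j\leq p$. The formula holds because its right side is a $\sigma$-linear ring homomorphism that lifts Frobenius and sends $z_u$ to $z_u^p$. If $f\in R$, then by \eqref{derivative} a term with $\beta_1+\dots+\beta_d=e$ lies in $(p\delta^{-4p})^eR'$. Hence
\[
\Phi(f)\in f^p+\delta^p\varpi R'\qquad\text{for } f\in R.
\]
In particular $\Phi(R)\subset R'$, and $\Phi(\delta_l)$ is $\delta_l^p$ times a unit of $R'$. Thus $\Phi(\ud^{-a}R)\subset\ud^{-pa}R'$ for every $a \in \Z^n$. As $z^\alpha\in\delta^{-dp}R$ for $\alpha\in I$, we obtain
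\begin{equation}\label{forward}
\Theta\bigl((\ud^{-a}R)^I\bigr)\subset\sum_{\mu=0}^{j-1}p^\mu\,\ud^{-pa}\,\delta^{-(d+5\mu)p}R.
\end{equation}
This implies the first inclusion.

\emph{The second inclusion modulo $p$.} Let $f\in R/p$ and write $f=\sum_\alpha z^\alpha f_\alpha^p$ with $f_\alpha\in(R/p)[1/\delta]$. Then
\[
(-1)^df_\alpha^p=(\partial_1\cdots\partial_d)^{p-1}\Bigl(f\prod_u z_u^{p-1-\alpha_u}\Bigr).
\]
By \eqref{derivative}, the right side lies in $\delta^{-3dp}(R/p)$. Since $R/p$ is normal, $f_\alpha\in\delta^{-3d}(R/p)$. Multiplying by $p$-th powers, we see that for any $b\in\Z^n$, every element of $\ud^{-pb}R$ is congruent modulo $pR[1/\delta]$ to an element of $\Theta((\ud^{-b}\delta^{-3d}R)^I)$.

\emph{The second inclusion modulo $p^j$.} Fix $a$, and for $\nu\geq0$ put
\[
P_\nu=\ud^{-pa}\delta^{-c\nu p}R,\qquad Q_\nu=\sum_{\mu\geq\nu}p^\mu P_\mu .
\]
Let $\nu<j$ and $f\in P_\nu$. Choose $g\in(\ud^{-a}\delta^{-c\nu-3d}R)^I$ with $\Theta(g)\equiv f$ modulo $p$. By \eqref{forward},
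\[
f-\Theta(g)=\sum_{\mu\geq0}p^\mu y_\mu,\qquad y_\mu\in\ud^{-pa}\delta^{-(c\nu+4d+5\mu)p}R.
\]
For $\mu\geq1$ we have $4d+5\mu\leq c\mu$, so $y_\mu\in P_{\nu+\mu}$. Also $y_0\in P_{\nu+1}\cap pR[1/\delta]=pP_{\nu+1}$. Therefore $p^\nu(f-\Theta(g))\in Q_{\nu+1}$. Since $c\nu+3d\leq cj$, this proves
\[
Q_\nu\subset\Theta\bigl((\ud^{-a}\delta^{-cj}R)^I\bigr)+Q_{\nu+1}.
\]
As $P_0\subset Q_0$ and $Q_j=0$, the second inclusion follows.
\end{proof}

\begin{Theorem}\label{frobenius}
If $p\geq p_0$, $1\leq j\leq\min(m,p)$ and $|a|\leq m$, then
\[
\bigl|\ell^i_{p,j}(pa)-p^d\,\ell^i_{p,j}(a)\bigr|\leq Cj^2p^dm^{d-1}.
\]
\end{Theorem}
\begin{proof}
Let $w=cj\one$, so that $|a\pm w|\leq(1+c)m$. Lemma \ref{poles} gives inclusions of sheaves of $W$-modules
\[
\Theta\bigl(\cO(a-w)^I\bigr)\subset\cO(pa)\subset\Theta\bigl(\cO(a+w)^I\bigr).
\]
Up to a twist by $\sigma$, which does not affect lengths, the natural map
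\[
H^i(X_{p,j},\cO(a-w))^I\to H^i(X_{p,j},\cO(a+w))^I
\]
therefore factors through $H^i(X_{p,j},\cO(pa))$. By Lemma \ref{lipschitz}, its image has length at least $p^d(\ell^i_{p,j}(a)-Cj^2m^{d-1})$. This is the required lower bound for $\ell^i_{p,j}(pa)$. In the same way, the inclusions
\[
\cO(p(a-w))\subset\Theta\bigl(\cO(a)^I\bigr)\subset\cO(p(a+w))
\]
give $p^d\ell^i_{p,j}(a)\geq\ell^i_{p,j}(pa)-Cj\cdot pj\cdot(pm)^{d-1}$.
\end{proof}

\section{Torsion in the Cohomology of the Model}\label{section4}

We keep the notation of Section \ref{model}. Our goal is to bound the torsion at all primes at once.

\begin{Theorem}\label{torsion}
If $m\geq1$ and $|a|\leq m$, then
\[
\sum_{p\geq p_0}\tau_p(a)\log p\leq Cm^{d+1}.
\]
\end{Theorem}
\begin{proof}
We will control the torsion by a matrix of rank $O(m^d)$ whose entries have size $e^{O(m)}$.

For $b\in\Z_{\geq0}^n$ let $\Gamma_b=H^0(\cur{X},\cO(b))\subset K(X)$. The tautological bundle on $\mathbf{P}(\bigoplus_l\cO(\cur{Z}_l))$ is ample. By Serre's theorems, $\bigoplus_b\Gamma_b$ is a finitely generated $A$-algebra, and there is $b_0$ such that $\cO(b)$ has no higher cohomology on $\cur{X}$ when $b\geq b_0\one$. Hence there is a finite set $\Omega\subset K(X)$ such that each $\Gamma_b$ is spanned over $A$ by certain products of at most $n|b|+1$ elements of $\Omega$. We enlarge $\Omega$ so that it contains $1$, as well as sections $s_1,\dots,s_e\in\Gamma_{\one}$ that generate $\cO(\one)$.

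Put $N=m+b_0$. The Koszul complex of $s_1^N,\dots,s_e^N$ gives an acyclic resolution
\[
0\to\cO(a)\to\cO(a+N\one)^{\oplus e}\to\cO(a+2N\one)^{\oplus\binom{e}{2}}\to\cdots .
\]
So $H^i(\cur{X},\cO(a))$ is the cohomology of a complex with terms
\begin{equation}\label{koszul}
G^i=\Gamma_{a+(i+1)N\one}^{\oplus\binom{e}{i+1}},\qquad 0\leq i<e.
\end{equation}
Let $B^i\subset G^i$ be the module of coboundaries. Both modules have rank $O(m^d)$. There is an integer $T=O(m)$ such that both are spanned by finitely many vectors each of whose components is zero or, up to sign, a product of $T$ elements of $\Omega$.

Fix a basis of $K(X)$ over $K(z_1,\dots,z_d)$ whose first element is $1$. Let $0\neq D\in\Lambda[z]$ be a common denominator for the matrices of multiplication by the elements of $\Omega$. Let $\rho(f)$ be $D^T$ times the coordinate vector of $f\in K(X)$. Define the norm of a polynomial with integer coefficients to be the sum of the absolute values of its coefficients. This norm is submultiplicative. Consequently there is a constant $C_1 \geq 1$ such that, if $f$ is a product of $T$ elements of $\Omega$, the entries of $\rho(f)$ lie in $\Lambda[z]$ and have norm at most $C_1^T$.

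Applying $\rho$ to each component and expanding in monomials in $z$, we embed $G^i$ in a finite free $A$-module $F$. The submodule $B^i$ becomes the column span of a matrix $M$ over $\Lambda$, of rank $q=O(m^d)$, whose entries have norm at most $C_1^T$. We have inclusions
\[
H^i(\cur{X},\cO(a))\subset G^i/B^i\subset F/B^i .
\]
If $q=0$ there is no torsion. Otherwise fix a nonzero $q\times q$ minor $P\in\Lambda$ of $M$. By the Smith normal form over $\Lambda_{(p)}$, the torsion of $(F/B^i)\otimes_A\Lambda_{(p)}$ has length at most $v_p(P)$. The integer $\prod_pp^{v_p(P)}$ divides all coefficients of $P$, so
\[
\sum_pv_p(P)\log p\leq\log\bigl(q!\,C_1^{Tq}\bigr)=O(m^{d+1}).
\]
Summing over $0\leq i<e$ finishes the proof.
\end{proof}

\section{The Rate of Convergence}\label{section5}

We remain in the setting of Section \ref{model}. Fix $i$ and a vector $v\in\mathbf{R}^n$ with $|v|\leq1$. Let $a(m)=\lfloor mv\rfloor$, rounded coordinatewise, so that $|a(m)|\leq m$. Define
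\[
g(m)=\frac{h^i(a(m))}{m^d},\qquad g_{p,j}(m)=\frac{\ell^i_{p,j}(a(m))}{jm^d}.
\]
All constants below are independent of $v$. There is a constant $C_0$ that bounds $g$ and all the $g_{p,j}$, and for which
\begin{align}
|g(N)-g(m)|&\leq C_0\,\frac{N-m}{m} &&\text{if } N\geq m,\label{slow}\\
|g_{p,j}(N)-g_{p,j}(m)|&\leq C_0\,\frac{j}{m} &&\text{if } \lfloor N/p\rfloor=m,\ p\geq p_0,\ j\leq\min(m,p).\label{scale}
\end{align}
The boundedness and \eqref{slow} follow from Lemma \ref{lipschitz}. For \eqref{scale}, note that $|a(N)-pa(m)|\leq3p$ and $1-d/m\leq(pm/N)^d\leq1$. By Lemma \ref{lipschitz}, $g_{p,j}(N)$ thus differs from $\ell^i_{p,j}(pa(m))/(j(pm)^d)$ by $O(1/m)$, and Theorem \ref{frobenius} applies. Finally, \eqref{coefficients} becomes
\begin{equation}\label{excess}
0\leq g_{p,j}(m)-g(m)\leq\frac{\tau_p(a(m))}{jm^d}.
\end{equation}
We use the prime number theorem in the form $\sum_{p\leq x}\log p=x+O(x/\log^2x)$; see \cite[Chapter 6]{MV}.

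\begin{Lemma}\label{monotone}
If $N\geq\max(2,m^{d+3})$, then
\[
g(N)\leq g(m)+\frac{C}{m}+\frac{C}{\log N}.
\]
\end{Lemma}
\begin{proof}
Since $g$ is bounded, we may assume that $N$ is large. Put $x=N/m$. Then $x\geq\sqrt{N}$ and $m^{d+1}\leq x^{(d+1)/(d+2)}$. The sum of $\log p$ over the primes $x<p\leq x+x/\log x$ is asymptotic to $x/\log x$, which exceeds the bound $Cm^{d+1}$ of Theorem \ref{torsion}. So one of these primes has $\tau_p(a(m))=0$. By \eqref{excess} and \eqref{scale},
\[
g(pm)\leq g_{p,1}(pm)\leq g_{p,1}(m)+\frac{C_0}{m}=g(m)+\frac{C_0}{m}.
\]
By \eqref{slow}, $|g(pm)-g(N)|\leq C_0/\log x$.
\end{proof}

Letting $N\to\infty$ gives $\limsup g\leq g(m)+C/m$ for every $m$. Hence $g$ has a limit $\gamma$, and the differences $e_m=g(m)-\gamma$ satisfy
\begin{equation}\label{lower}
e_m\geq-C/m.
\end{equation}
So far only $j=1$ has been used. The bound from above requires higher powers of $p$.

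\begin{Theorem}\label{squares}
We have $\sum_{m\geq1}e_m^2/m\leq C$. Moreover, $e_N\leq C/\sqrt{\log N}$ for $N\geq2$, and $e_N=o(1/\sqrt{\log N})$ for each fixed $v$.
\end{Theorem}
\begin{proof}
By \eqref{lower}, the integers $m$ with $e_m<4C_0/m$ contribute at most $C\sum m^{-3}$ to the sum. Let $\Sigma$ be any finite set of integers $m$ with $e_m\geq4C_0/m$. For $m\in\Sigma$ put
\[
j_m=\Bigl\lfloor\frac{me_m}{4C_0}\Bigr\rfloor,\qquad\text{so that}\qquad 1\leq j_m\leq m,\quad j_m\geq\frac{me_m}{8C_0}.
\]
Take $N$ so large that, for all $m\in\Sigma$, we have $g(N)\leq\gamma+e_m/4$ and $N/(m+1)\geq\max(p_0,m)$. Let $p$ be a prime in the interval $J_m=(N/(m+1),N/m]$. By \eqref{excess} and \eqref{scale},
\[
\frac{\tau_p(a(N))}{j_mN^d}\geq g_{p,j_m}(N)-g(N)\geq g(m)-\frac{C_0j_m}{m}-g(N)\geq\frac{e_m}{2}.
\]
Thus
\[
\tau_p(a(N))\geq\frac{me_m^2}{16C_0}N^d\qquad\text{for all primes } p\in J_m.
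\]
The intervals $J_m$ are disjoint, so Theorem \ref{torsion} gives
\[
\sum_{m\in\Sigma}me_m^2\cdot\frac1N\sum_{p\in J_m}\log p\leq C.
\]
As $N\to\infty$, the factor $N^{-1}\sum_{p\in J_m}\log p$ tends to $1/(m(m+1))$. Therefore $\sum_{m\in\Sigma}e_m^2/(m+1)\leq C$, with $C$ independent of $\Sigma$. This proves the first assertion.

Now let $N$ be large. For $\log N\leq m\leq N^{1/(d+3)}$, Lemma \ref{monotone} gives $e_m\geq e_N-C/\log N$. The sum of $1/m$ over this range is at least $(\log N)/(2d+6)$. Hence
\[
e_N\leq\frac{C}{\log N}+\Bigl(\frac{2d+6}{\log N}\sum_{m\geq\log N}\frac{e_m^2}{m}\Bigr)^{1/2}.
\]
The last sum is bounded, and tends to $0$ for fixed $v$. Together with \eqref{lower}, this proves the remaining assertions.
\end{proof}

We can now deduce the results of the introduction.

\begin{proof}[Proof of Theorems \ref{rate} and \ref{uniform}]
First let $X$ be integral, smooth and projective, so that we are in the setting of Section \ref{model}. Given $0\neq b\in\Z^n$, take $v=b/|b|$. Then $a(m|b|)=mb$ for every $m$. It follows that $\widehat{h}^i(X,\cO(b))=d!\,|b|^d\gamma$ and
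\[
\frac{h^i(mb)}{m^d/d!}-\widehat{h}^i(X,\cO(b))=d!\,|b|^d\,e_{m|b|}.
\]
For fixed $b$, Theorem \ref{rate} for $\cO(b)$ now follows from \eqref{lower} and Theorem \ref{squares}. Taking $m=1$ instead, and using that the constants do not depend on $v$, we get
\[
-C|b|^{d-1}\leq h^i(b)-\frac{\widehat{h}^i(X,\cO(b))}{d!}\leq\frac{C|b|^d}{\sqrt{\log(2+|b|)}}.
\]
Each $\cur{L}^a$ is isomorphic to some $\cO(b)$ with $|b|\leq C|a|$, and the case $b=0$ is trivial. This proves Theorem \ref{uniform} for such $X$ and $\cur{F}^\bullet=\cO_X$.

In general, Chow's lemma and resolution of singularities provide a smooth projective $\widetilde{Y}$ for each $d$-dimensional component $Y$. Theorem \ref{reduction}, applied to $Y$, shows that $\widehat{h}^s(\widetilde{Y},\cur{L}^a)=\widehat{h}^s(Y,\cur{L}^a|_Y)$. Applied to $X$, it expresses $E^i(a)$, up to $O(|a|^{d-1})$, as a linear combination of the error terms on the $\widetilde{Y}$ with fixed non-negative coefficients. This proves Theorem \ref{uniform}. In particular $\widehat{h}^i(X,\cur{L})=\sum_Y\rank_Y\cO_X\cdot\widehat{h}^i(\widetilde{Y},\cur{L})$. So $\eps_m$ is, up to $O(1/m)$, the same combination of the corresponding sequences on the $\widetilde{Y}$, and Theorem \ref{rate} follows.
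\end{proof}

\begin{proof}[Proof of Corollary \ref{computable}]
By the preceding proof, it is enough to treat $\cO(b)$ in the setting of Section \ref{model}. The function $m\mapsto h^i(mb)$ is computed from the complex \eqref{koszul} by linear algebra over $\Q(t_1,\dots,t_r)$. Fix an integer $C$ as in Theorem \ref{rate}. If $\log m>C^2N^2$, then the rational number $d!\,h^i(mb)/m^d$ is within $1/N$ of $\widehat{h}^i(X,\cO(b))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
We may assume that the ground field is algebraically closed.

In characteristic $0$, Theorem \ref{reduction} reduces us to a smooth projective variety, and Theorem \ref{rate} gives the lower bound. For the upper bound we count leading exponents, as in the theory of Okounkov bodies \cite{LM}. Choose the $Z_l$ and $z_u$ as in Section \ref{model}, with $\cur{L}=\cO(b)$. After subtracting constants, the $z_u$ are local parameters at a closed point of $X\setminus Z$. Choose a basis $(f_\lambda)$ of $H^0(X,\cO(mb))$ whose expansions at this point have distinct lexicographically smallest exponents. The products $f_\lambda^Nz^\alpha$ with $0\leq\alpha_u<N$ again have distinct smallest exponents, and they are sections of $\cO(Nmb+Nd\one)$. By Lemma \ref{lipschitz},
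\[
N^dh^0(mb)\leq h^0(Nmb+Nd\one)\leq h^0(Nmb)+CN^dm^{d-1}.
\]
Dividing by $N^d$ and letting $N\to\infty$ gives the upper bound.

In characteristic $p$ we use Frobenius as in \cite{Li}. Choose a power $q$ of $p$ such that the $q$-th power map $F:X\to X$ factors through $X_{\red}$. Then $F_*\cur{L}^{\otimes r}$ is an $\cO_{X_{\red}}$-module, of generic rank $q^d\rank_Y\cO_X$ along each $d$-dimensional component $Y$. By the projection formula and Lemma \ref{generic}, for $0\leq r<q$ we have
\[
h^0(X,\cur{L}^{\otimes(qm+r)})=q^d\sum_Y\rank_Y\cO_X\cdot h^0(Y,\cur{L}^{\otimes m})+O(m^{d-1}).
\]
This reduces us to the case where $X$ is integral. In that case the same formula, with $q=p$ and $r=0$, shows that $u(m)=h^0(X,\cur{L}^{\otimes m})/m^d$ satisfies $|u(pm)-u(m)|\leq C/m$. Hence $|u(p^em)-u(m)|\leq2C/m$ for all $e$. The volume on a variety is a limit \cite{Cut}, so $u(p^em)\to\vol_X(\cur{L})/d!$ as $e\to\infty$, and the theorem follows.
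\end{proof}

\end{document}
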